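\documentclass[aps,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}

\newcommand{\K}{\mathcal{K}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\e}{\epsilon}
\newcommand{\x}{\mathbf{x}}
\newcommand{\z}{\mathbf{z}}
\renewcommand{\P}{\mathbb{P}}

\begin{document}

\title{Exact Maxwell counting and the intermediate phase of adaptive networks}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The cavity method predicts that a random network which rewires itself to
avoid redundant constraints passes through an intermediate phase before
becoming stressed. We prove this prediction, both for the constraint
satisfaction model in which it was made and for generic bar frameworks in
every dimension $d\geq2$, and we obtain the partition function up to a
factor $1+o(1)$. In the intermediate phase the number of redundant
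constraints has an explicit limit law, and rigidity percolates with a
probability strictly between 0 and 1, which we compute. The main step is to
show that Maxwell counting on a random core holds with no error at all. This
proves a conjecture of Lew, Nevo, Peled and Raz and a conjecture of Gruda and
Peled, and gives an asymptotic formula for the number of minimally rigid
graphs.
\end{abstract}

\maketitle

A network of bars becomes rigid, and then stressed, as bonds are added to it.
This transition is central to the theory of network glasses~\cite{glass},
where it was proposed that a network able to reorganize postpones stress and
opens an intermediate phase~\cite{TJCP,BBLS}. Rivoire and Barr\'e~\cite{RB}
described this adaptive intermediate phase (AIP) on random graphs. With the
non-rigorous cavity method they computed the large deviations of the number
of redundant constraints, and located both boundaries of the phase. A
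calculation at exponential order cannot tell whether a network in the AIP is
rigid, since a single bond may decide the matter. In simulations, the
probability of rigidity grows from 0 to 1 across the phase~\cite{BBLS,CBM}.

Rigorous work has mostly concerned typical graphs. The threshold is known for
orientability~\cite{orient,Lelarge}, for planar rigidity~\cite{KMT,BLM} and,
through recent work of Peled, in every dimension~\cite{Peled}. Above the
threshold, Peled finds the number of redundant constraints on $N$ nodes up to
$o(N)$. This leaves open the conjecture of Lew, Nevo, Peled and
Raz~\cite{LNPR} that the whole $((d+1)+d)$-core is rigid. On the side of
atypical graphs, Gruda and Peled~\cite{GP} have counted minimally rigid
graphs, which form the end point of the AIP at zero temperature, up to a
factor $e^{o(N)}$. They show that a random core with just enough bonds is
rigid with probability $e^{-o(N)}$, and conjecture that this probability
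tends to 1.

Here we prove both conjectures, by showing that Maxwell counting on a random
core is exact (Result~1). We then count, up to a factor $1+o(1)$, the graphs
with atypically few redundant constraints (Result~2). This establishes the
phase diagram of Ref.~\cite{RB} and gives the limit laws inside the AIP
(Result~3), as well as the number of minimally rigid graphs (Result~4).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\paragraph*{Random bond models ---}

Fix $d\geq2$. Graphs are simple and labeled, ``whp'' means with probability
tending to 1, $a\sim b$ means $a/b\to1$, and $a_+=\max(a,0)$. A set $S$ of
nodes spans $m(S)$ bonds and has \emph{excess} $j(S)=m(S)-d|S|$. We treat two
definitions of the number $E_r[G]$ of redundant constraints.

In the \emph{arrow model} of Ref.~\cite{RB}, $E_r$ is the least number of
bonds to delete so that the others can be oriented with at most $d$ arrows
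toward each node. By Hall's theorem, $E_r=\max_Sj(S)$. For this model we put
$\ell=0$.

In the \emph{bar model}, the nodes have generic positions
$\x_v\in\mathbb{R}^d$. A velocity field $\z$ \emph{stretches} the pair $vw$
if $(\z_v-\z_w)\cdot(\x_v-\x_w)\neq0$, and is a \emph{flex} if it stretches
no bond. Translations and rotations give $\ell=d(d+1)/2$ trivial flexes. A
\emph{stress} is a weighting $\omega$ of the bonds with
$\sum_w\omega_{vw}(\x_w-\x_v)=0$ for all $v$. Here $E_r$ is the dimension of
the space of stresses, so that a graph with $N$ nodes and $M$ bonds has
$dN-M+E_r$ independent flexes.

In both models $M-E_r$ is the rank function of a matroid, and deleting a node
of degree at most $d$ leaves $E_r$ unchanged. A bond is \emph{stressed} if
its deletion lowers $E_r$. A graph is \emph{rigid} if any further bond
between its nodes would be redundant. Unless it is complete, a rigid graph
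has $N\geq d+2$ nodes and rank $dN-\ell$. Attaching a new node by $d$ bonds
preserves the property of having rank $dN-\ell$. For bars we use three more
classical facts~\cite{GSS,BR}. Rigidity is preserved by an \emph{edge split},
which replaces a bond by a new node joined to its two ends and to $d-1$ other
nodes. The complete bipartite graph with parts of sizes $d+1$ and at least
$\ell$ is rigid. For $d=2$, every minimal graph carrying a stress is rigid.

The adaptive network at inverse temperature $y\in(0,\infty]$ is the measure
$\P_y(G)=e^{-yE_r[G]}/\Z_N(y)$ on graphs with $N$ nodes and $M$ bonds, where
$M/N\to\alpha$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\paragraph*{Core and hull ---}

We decompose graphs in the manner of Refs.~\cite{GP,forging}. Repeatedly
deleting nodes of degree at most $d$ (\emph{peeling}) leaves the \emph{core}
$C$, with $n$ nodes, $m$ bonds and excess $j=m-dn$. Peeling never lowers the
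excess. The Maxwell count of a non-empty core is
\begin{equation}
J=m-dn+\ell,\qquad\text{and}\qquad E_r\geq J_+ .
\end{equation}
The \emph{hull} $H$, or $((d+1)+d)$-core, is grown from $C$ by adding nodes
which have at least $d$ neighbors among those already present. The $p$ added
nodes form the \emph{mantle}, and we write $h=n+p$. Let each of them point to
its earlier neighbors. It has exactly $d$ of these: otherwise it would form,
with $C$ and the nodes reachable from it, a larger subgraph of minimum degree
$d+1$. Hence $j(H)=j$.

An acyclic orientation of a graph is determined by its out-degrees. Mantles
therefore correspond to the acyclic choices of a $d$-subset of $H$ for each
of the $p$ nodes. Choose these subsets at random, with $dp/h\to a<1$. By the
method of moments, the numbers of directed cycles of lengths $i\geq1$ tend to
independent Poisson variables of means $a^i/i$, and their expectations are at
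most $(dp/h)^i$. The number of mantles is thus
\begin{equation}\label{eq:mantle}
\mathcal{M}(n,p)\sim\Big(1-\frac{dp}{h}\Big)\binom{h}{d}^{p}.
\end{equation}

Let $f(\lambda)$, $f_>(\lambda)$ and $g(\lambda)$ be the sums of
$\lambda^i/i!$ over $i\geq d$, $i>d$ and $i<d$, and define
\begin{equation}
\psi=e^{-\lambda}f,\qquad \kappa=\frac{\lambda^d}{(d-1)!\,f},\qquad
u=\frac\lambda2+\kappa-d,\qquad
\sigma=2\lambda u'=\lambda(1-\kappa)-2\kappa u .
\end{equation}
Then $\lambda\psi'/\psi=\kappa$ decreases from $d$ to 0, and
$(u\psi)'=(1-\kappa)\psi/2$. So $u$ has a single positive zero $\lambda_c$,
at which $\kappa<1$. For $\lambda\geq\lambda_c$, integration gives
$0\leq u\leq(\lambda-\lambda_c)(1-\kappa)/2$, and therefore
\begin{equation}\label{eq:signs}
\kappa<1,\qquad\sigma>0,\qquad\lambda>2d-2 .
\end{equation}
The threshold for typical graphs is
$\alpha_c=\lambda_c/[2\psi(\lambda_c)]$~\cite{orient,Peled}.

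Let $\K(n,m)$ be the set of graphs with $n$ nodes, $m$ bonds and all degrees
above $d$. Let $D$ be a Poisson variable conditioned to exceed $d$, with
parameter $\lambda$ such that its mean $\lambda/(1-\kappa/d)$ is $2m/n$. Then
$m\geq dn$ amounts to $\lambda\geq\lambda_c$. When $2m/n$ has a finite limit
larger than $d+1$, Pittel and Wormald~\cite{PW} give
\begin{equation}\label{eq:PW}
|\K(n,m)|\sim(2m-1)!!\;e^{-(\lambda+\kappa)/2-(\lambda+\kappa)^2/4}\;
[z^{2m}]f_>(z)^n .
\end{equation}
A uniform element of $\K(n,m)$ is obtained by drawing degrees as copies of
$D$ conditioned on their sum, pairing half-bonds at random, and conditioning
on simplicity, an event whose probability stays bounded away from 0. Whp
$\sum_v2^{\deg v}=O(n)$, and the graph converges locally to the
Galton--Watson tree with degree law $D$. In this tree the nodes of degree
$d+1$ form a branching process of mean $\kappa$.

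%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\paragraph*{Infinite temperature ---}

Rivoire and Barr\'e proposed, and checked numerically, that Maxwell counting
is exact on the core. This is true down to the last bond.

\medskip\noindent
{\bf Result 1.} {\it Let $K$ be uniform in $\K(n,m)$, with
$m/n\to\mu\in[d,\infty)$. In both models, whp $E_r[K]=J_+$. If $J\geq1$, whp
all but $o(n)$ bonds of $K$ are stressed.}
\medskip

For bars, the case $J=0$ is the conjecture of Ref.~\cite{GP}. The core of a
typical graph with $\alpha>\alpha_c$ is uniform given $(n,m)$ and has
$\mu>d$~\cite{PSW,orient}. It is therefore rigid, and so is the hull, which
is the conjecture of Ref.~\cite{LNPR}.

We first show that, for some $\delta>0$, whp $K$ has the following
properties.
\begin{itemize}
\item[(a)] If $|S|\leq\delta n$, then $m(S)\leq1.1|S|$.
\item[(b)] If $|T|\leq\delta n$ and each node of $T$ has fewer than $d$
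neighbors outside $T$, then $T$ induces disjoint cycles, whose nodes have
degree $d+1$ in $K$.
\item[(c)] If $|S|\geq(1-\delta)n$, then $j(S)\leq j$.
\item[(d)] For a constant $\gamma_0>0$, at least $\gamma_0\min(|S|,n-|S|)$
bonds leave any set $S$.
\item[(e)] For each $\beta>0$ there is $\gamma>0$ such that
$j(S)\leq j_+-\gamma n$ whenever $\beta n\leq|S|\leq(1-\beta)n$.
\end{itemize}

Consider subgraphs made of $s$ nodes joined by $i>1.1s$ paths, possibly
closed, of total length at most $2\delta n$, whose inner nodes have degree
$d+1$ in $K$. Write $A$ for constants. The $s$ nodes and a set of half-bonds
on them can be chosen in at most $(An)^s/s!$ ways, and these half-bonds
matched in at most $(2i)^i$ ways. Since $\kappa<1$, for small $\delta$ each
path, summed over its length, contributes a factor at most $A/n$. The
expected number of such subgraphs is at most
\begin{equation}\label{eq:kernel}
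\sum_{i\leq2\delta n}\ \sum_{s<i/1.1}\frac{(An)^s}{s!}\Big(\frac{2Ai}{n}\Big)^i
\leq\sum_{i\leq2\delta n}i\Big[A'\Big(\frac in\Big)^{1/11}\Big]^i=o(1).
\end{equation}
Paths of length one give (a). In (b), each node has at least two neighbors in
$T$, and those with exactly two have degree $d+1$. A component other than a
cycle would be a subgraph of the above kind with $i\geq3s/2$. For (c), add to
$S$, as long as possible, nodes having at least $d$ neighbors in it. This
does not lower $j(S)$. By (b) the remaining nodes form cycles, and adding
them leaves the excess unchanged.

Property (d) follows from (a) when $S$ or its complement has at most
$\delta n$ nodes. Otherwise $S$ holds a fraction $x$ of the half-bonds, with
$x$ bounded away from 0 and 1. The probability that at most $\gamma_0n$ bonds
leave $S$ is at most $x^{mx}(1-x)^{m(1-x)}e^{an}$, where $a\to0$ with
$\gamma_0$. The sum over all sets with this $x$ is at most
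$e^{an}\prod_v[x^{\deg v/2}+(1-x)^{\deg v/2}]$. This is exponentially small
for small $\gamma_0$, because all degrees are at least 3.

For (e), perturb $K$ by letting each bond, with probability $\tau$, lose one
of its ends at random. It can then be assigned only to its other end. We use
Lelarge's theorem on incidence graphs with a Galton--Watson local
limit~\cite{Lelarge}, in the following case. There are $\mu$ bonds per node,
a fraction $\tau$ of them with one end and the others with two. Nodes have
capacity $d$, degree law $D'$ and offspring law $\hat D'$. The theorem states
that the least number of unassigned bonds per node tends to
\begin{equation}\label{eq:Lelarge}
\max_{0\leq w\leq1}\Big\{\mu[\tau x+(1-\tau)x^2]
-d\,\P[{\rm Bin}(D',w)>d]\Big\},\qquad
x=\P[{\rm Bin}(\hat D',w)\geq d].
\end{equation}
Our $D'$ is a thinning of $D$, which only rescales $w$. So
\eqref{eq:Lelarge} is at most $\max_w[\Phi(w)+\tau\mu x(1-x)]$, where now
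\begin{equation}
x=\frac{\psi(\lambda w)}{\psi(\lambda)},\qquad
\Phi=\mu x^2-d\,\P[{\rm Bin}(D,w)>d],\qquad \Phi'=2\mu x'(x-w).
\end{equation}
Since $d\ln(x/w)/d\ln w=\kappa(\lambda w)-1$, the ratio $x/w$ rises from 0
and then falls to 1. Thus $\Phi$ decreases and then increases. Its maximum
$\mu-d$ is reached only where $x(1-x)=0$, and \eqref{eq:Lelarge} is at most
$\mu-d+o(\tau)$. Now pick, before the perturbation, a set $S$ of largest
excess among those in (e). By (d), the perturbation leaves whp at least
$j(S)+\tau\gamma_0\beta n/3$ bonds unassigned. Taking $\tau$ small proves
(e).

Properties (a), (c) and (e) give $\max_Sj(S)=j_+$, which is the first claim
of Result~1 for arrows.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\paragraph*{Stress implies rigidity ---}

For bars with $d\geq3$, the excesses do not determine $E_r$. We must show
that, whp, $K$ is rigid if it carries a stress. The idea is that after a few
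redundant bonds are added, the stressed subgraph has only $o(n)$ flexes. By
(e) it must then fill the core.

Dress $K$ with a random mantle of $\lfloor n/d\rfloor$ nodes and relabel at
random. This gives a graph $G$ on $h$ nodes, uniform in the set $\Hh(n,m)$ of
hulls on these nodes whose core has $n$ nodes and $m$ bonds. Its stresses are
those of $K$, and every flex of $K$ extends to it. The purpose of the mantle
is to hide the position of a deleted bond. Call a bond $b$ of $K$
\emph{ordinary} if peeling $K-b$ deletes $i\leq L$ nodes, each with exactly
$d$ bonds. By local convergence and $\kappa<1$, the expected fraction of
ordinary bonds tends to 1 as $L\to\infty$. For ordinary $b$, the graph $G-b$
lies in $\Hh(n-i,m-1-di)$, and Eqs.~\eqref{eq:mantle} and \eqref{eq:PW} give
\begin{equation}\label{eq:ratio}
\sum_{i\leq L}|\Hh(n-i,m-1-di)|\leq\frac{A_L}{n}\,|\Hh(n,m)| ,
\end{equation}
with $A_L$ independent of $n$.

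\emph{(i) Bodies.} As in Ref.~\cite{LNPR}, we look for large cliques in the
rigidity closure. A pair of nodes is \emph{linked} if no flex stretches it. A
\emph{body} is a maximal set of mutually linked nodes. Every flex is trivial
on each body, and two bodies share fewer than $d$ nodes. There are therefore
$O(\ln h)$ \emph{large} bodies, meaning those with at least $h/\ln h$ nodes.
A linked pair is \emph{thin} if it lies in no large body.

Any graph on $h$ nodes has at most $\varepsilon_hh^2$ thin pairs, where
$\varepsilon_h\to0$. Indeed, by convexity, $\varepsilon h^2$ pairs contain a
complete bipartite graph with parts of sizes $d+1$ and $a(\varepsilon)h$,
with $a(\varepsilon)>0$. This graph is rigid, so if its pairs are linked it
lies in a large body.

\emph{(ii) Stressed bonds lie in large bodies.} Draw $t$ random pairs of
nodes, independently of $G$. Let $F$ consist of those which lie in the core
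and are linked in $G$. Let $X\subset K+F$ be the graph of stressed bonds of
$G+F$, and $V$ its node set. If $b\in X\cap K$, then $G-b+F$ has the same
flexes as $G$, hence the same thin pairs. A couple $(G,b)$ with $b\in X$ thin
and ordinary is thus specified by $G-b$, a subset $F$ of the $t$ pairs, and a
thin pair of $G-b+F$. By \eqref{eq:ratio}, the expected number of such bonds
is at most $2^tA_L\varepsilon_hh^2/n$. We let $t$ and $L$ tend to infinity so
slowly that this is $o(n)$. Then whp $X$ has $o(n)$ thin bonds.

\emph{(iii) Tame flexes.} Call a velocity field \emph{tame} if, for every
large body $A$, it agrees with some trivial flex on all but at most
$\delta n/2$ nodes of $A\cap C$. A field which is not tame stretches a number
of order $n^2$ of pairs in the offending set $A\cap C$. To see this, draw
$d+1$ nodes of that set. If no pair among the first $d$ is stretched, the
field agrees on them with a trivial flex. With probability at least
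$\delta/2$ it differs from this flex at the last node, and then it stretches
a pair containing that node.

For each unstressed bond $b$ of $K$ fix, before drawing $F$, a flex $\z^b$ of
$G-b$ which stretches $b$. If $\z^b$ stretches a pair of $F$, then $b\in X$.
So a bond for which $\z^b$ is not tame stays outside $X$ with a probability
exponentially small in $t$, and whp only $o(n)$ such bonds do. Now the fields
$\z^b$ with $b\in K\setminus X$ are flexes of $X$. Any flex of $X$, extended
by zero, becomes a flex of $K$ after subtraction of a combination of them,
and flexes of $K$ are tame. Hence the tame flexes span a subspace of
codimension $o(n)$ in the flexes of $X$, viewed as fields on $V$.

\emph{(iv) Stress forbids localized flexes.} Let $B$ be the set of nodes of
$V$ which are an end of a thin bond of $X$ or of a pair of $F$, or lie in two
large bodies, or lie on a cycle of $K$ of length at most 4. Whp $|B|=o(n)$. A
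node of $V\setminus B$ lies in exactly one large body, which contains all its
neighbors in $X$. Let $\z$ be a flex of $X$, let $A$ be a large body, and put
$T=\{v\in V\cap A:\z_v\neq0\}$. We claim that
\begin{equation}\label{eq:support}
|T|\leq\delta n\quad\Longrightarrow\quad|T|\leq45\,|B\cap A| .
\end{equation}
In the proof, neighbors are taken in $X$. A node of $T\setminus B$ has at
least $d+1$ neighbors, since it carries a stress. At most $d-1$ of them are
at rest, since it moves. So at least two are in $T$. Call the node
\emph{plain} if exactly two are. Its velocity is then normal to the
hyperplane through it and its $d-1$ neighbors at rest.

Three plain nodes cannot form a path $v_1v_2v_3$. Suppose that they do. As
$v_2$ lies on no short cycle, their three sets of neighbors at rest are
disjoint. For $d\geq3$, genericity then makes $\z_{v_1},\z_{v_2},\z_{v_3}$
linearly independent. On the other hand, at generic positions every stress
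$\omega$ and flex $\z$ satisfy
\begin{equation}\label{eq:Connelly}
\sum_w\omega_{vw}(\z_w-\z_v)=0\qquad\text{for all }v ,
\end{equation}
an infinitesimal form of an observation of Connelly~\cite{Connelly}. Indeed
the rank is locally constant, so $\omega$ extends smoothly to a stress at
nearby positions. Differentiating
$\sum_{vw}\omega_{vw}(\x_v-\x_w)\cdot(\z_v-\z_w)=0$ with respect to $\x_v$,
at fixed $\z$, gives \eqref{eq:Connelly}. With $\omega$ non-zero on all of
$X$, Eq.~\eqref{eq:Connelly} at $v_2$ is a non-trivial relation between the
three velocities, a contradiction. For $d=2$, a minimal stressed subgraph
through $v_1v_2$ contains all bonds at $v_1$ and $v_2$. It is rigid and has
two nodes at rest, so $\z_{v_1}=0$, again a contradiction.

Let $T$ contain $n_2$ plain nodes, $n_B$ nodes of $B$ and $n_3$ others. Let
$\Sigma$ be the sum of the degrees of the non-plain nodes in the graph that
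$X\cap K$ induces on $T$. Each plain node has a non-plain neighbor in $T$, so
$n_2\leq\Sigma$. Also $3n_3\leq\Sigma$, and $2n_2+\Sigma\leq2.2|T|$ by (a).
The last two inequalities give $\Sigma\leq6n_B+0.6|T|$. Then
$|T|\leq\frac43\Sigma+n_B\leq9n_B+0.8|T|$, which proves \eqref{eq:support}.

\emph{(v) One body fills the core.} By \eqref{eq:support} and $|B|=o(n)$, the
flexes of $X$ which move at most $\delta n/2$ nodes of $V\cap A$ are closed
under addition. They form a vector space, whose generic element moves every
node moved by any of them. Together they thus move at most $45|B\cap A|$
nodes of $V\cap A$. On that set, the tame flexes span a space of dimension at
most $\ell+45d|B\cap A|$. Summing over the large bodies, which cover
$V\setminus B$, and using (iii), we find that $X$ has only $o(n)$ independent
flexes.

Suppose now that $K$ carries a stress. Then $|V|>\delta n$ by (a). Since $X$
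carries all stresses of $K$, its number of bonds is
\begin{equation}
|X|=d|V|+E_r[X]-o(n)\geq d|V|+j_+-o(n).
\end{equation}
By (e), $|V|=n-o(n)$, and so $|X|\geq m-o(n)$. By (ii), all but $o(n)$ bonds
of $K$ lie inside large bodies. Partition $C$ by assigning each node to a
large body containing it, or to a class of its own if there is none. Only
$o(n)$ bonds join different classes. Summing (d) over the classes shows that
one body $A$ contains all but $o(n)$ nodes of $C$.

\emph{(vi) No node is left out.} By maximality of $A$, each node of
$C\setminus A$ has fewer than $d$ neighbors in $A$. By (b), if this set is
not empty it contains a cycle $v_1\dots v_r$, in which $v_i$ has a set $N_i$
of $d-1$ neighbors in $A\cap C$. The $N_i$ are not all equal, since a wheel
would violate (a). We may thus assume that some node $w$ lies in
$N_r\setminus N_1$. Start from the complete graph on $A$. Attach $v_1$ to
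$N_1\cup\{w\}$, then $v_i$ to $N_i\cup\{v_{i-1}\}$ for $1<i<r$, and insert
$v_r$ by splitting $wv_1$. The result is rigid, so the cycle belongs to the
body, a contradiction. Hence $C\subset A$ and $K$ is rigid.

Whp $K$ is thus stress-free or rigid, which means $E_r=J_+$. Finally, in
either model, this equality fails only on a fraction $o(1)$ of the sets on
the left of \eqref{eq:ratio}, and each graph there arises from at most $h^2$
couples $(G,b)$. If $J\geq1$, then whp $E_r[G-b]=J-1$ for all but $o(n)$
bonds $b$ of $K$. This completes the proof of Result~1.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\paragraph*{Finite temperature ---}

Let $\N(M,k)$ be the number of graphs with $N$ nodes, $M$ bonds and
$E_r\leq k$, so that
\begin{equation}\label{eq:mix}
\Z_N(y)=(1-e^{-y})\sum_{k\geq0}e^{-yk}\N(M,k).
\end{equation}
For $\lambda\geq\lambda_c$ and $0<q\leq1$, define
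\begin{equation}\label{eq:param}
\begin{split}
&Z=f(\lambda)+q^dg(\lambda/q),\qquad\eta=f(\lambda)/Z,\qquad
c=\lambda/(q\eta),\qquad\theta=c\eta,\qquad\nu=c(1-\eta),\\
&\alpha=\tfrac c2\,[1-(1-q)\eta^2],\qquad\e=\eta\,u(\lambda),\qquad
\Delta=\partial(\alpha,\e)/\partial(\ln\lambda,\ln q),\\
&s=\ln Z-(d+\e)\ln q-\alpha\ln c+\tfrac c2\,[(1-\eta)^2-q\eta^2],\\
&\chi=\tfrac12\kappa(\theta-\lambda)-\tfrac12(\lambda+\nu)
-\tfrac14(\lambda^2+2\theta\nu+\nu^2),
\end{split}
\end{equation}
where $\Delta$ is a Jacobian determinant. The line $q=1$ gives the typical
density $\bar\e(\alpha)$ of redundant constraints.

\medskip\noindent
{\bf Result 2.} {\it The map $(\lambda,q)\mapsto(\alpha,\e)$ is a bijection
from $\lambda\geq\lambda_c$, $0<q<1$ onto the region $\alpha>\alpha_c$,
$0\leq\e<\bar\e(\alpha)$, $\e>\alpha-d$. In both models, uniformly for
$(\alpha,\e)=(M/N,k/N)$ in compact subsets of this region,}
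\begin{equation}\label{eq:main}
\N(M,k)\sim\frac{q^\ell e^\chi}{2\pi(1-q)}\sqrt{\frac{1-\kappa}{\Delta}}\;
N^{M-1}e^{Ns}.
\end{equation}
{\it For a uniform graph among those counted, whp $E_r=J_+$ and
$h=\eta N+o(N)$, and $\P(k-J=i)=(1-q)q^i+o(1)$ for each $i\geq0$.}
\medskip

The rate function is therefore $\alpha-\alpha\ln2\alpha-s$. Its Legendre
transform is the cavity potential of Ref.~\cite{RB}, provided that the
Poisson weights printed there are read as $\lambda^i/i!$, and up to a term
$(d-\alpha)y$ which shifts the origin of energies. We prove Result~2 by
counting the graphs near one saddle point, and then showing that there are
almost no others. It is enough to treat sequences along which $(\alpha,\e)$
converges.

\emph{(i) Hulls.} The number of hulls on $h$ nodes with excess $j$ and mantle
size $p$ is $\binom hp|\K(n,m)|\mathcal{M}(n,p)$. Choose $\lambda$ with
$u(\lambda)=j/h$, and take $h$ independent Poisson variables of parameter
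$\lambda$ conditioned to be at least $d$. Then
\begin{equation}
\binom hp\,d!^{-p}\,[z^{2m}]f_>(z)^n=f(\lambda)^h\lambda^{-2m-dp}\,\Pi ,
\end{equation}
where $\Pi$ is the probability that the variables equal to $d$ sum to $dp$
and the others to $2m$. Per variable, these two sums have means $\kappa$ and
$\lambda$, variances $\kappa(d-\kappa)$ and $\lambda(1+\kappa)$, and
covariance $-\kappa\lambda$. Let
$\Delta_0=\kappa\lambda[(d-\kappa)(1+\kappa)-\kappa\lambda]>0$ be the
covariance determinant. Put $dp=\kappa h+\zeta$, so that
$m=\lambda h/2-\zeta$. By Eqs.~\eqref{eq:mantle} and \eqref{eq:PW} and the
local limit theorem, for $\zeta=O(\sqrt h)$ the number of hulls is asymptotic
to
\begin{equation}
\sqrt2\,(1-\kappa)e^{-\xi}\Big(\frac h\lambda\Big)^{dh+j}
\big(fe^{-\lambda/2}\big)^h\frac{d}{2\pi h\sqrt{\Delta_0}}
\exp\Big\{\frac{\zeta^2}{\lambda h}
-\frac{\lambda(1+\kappa)+4\kappa(d-\kappa)-4\kappa\lambda}{2h\Delta_0}\,
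\zeta^2\Big\},
\end{equation}
with
\begin{equation}\label{eq:xi}
\xi=\tfrac12(\lambda+d\kappa)+\tfrac14(\lambda+\kappa)^2 .
\end{equation}
The braces simplify to $-(1-\kappa)\sigma\zeta^2/(2h\Delta_0)$. By
\eqref{eq:signs}, $\zeta=0$ is a non-degenerate local maximum. After
exponential tilting, the local limit theorem gives for all small $\zeta/h$ a
continuous prefactor times the exponential of $h$ times a smooth function, so
Laplace's method applies. The number of hulls with $n/h$ in a small interval
around $1-\kappa/d$ is
\begin{equation}\label{eq:hull}
Q(h,j)\sim e^{-\xi}\sqrt{\frac{1-\kappa}{\pi\sigma h}}\,
\Big(\frac h\lambda\Big)^{dh+j}\big(f(\lambda)e^{-\lambda/2}\big)^h .
\end{equation}

\emph{(ii) The saddle point.} Each of the $r=N-h$ \emph{outer} nodes has
fewer than $d$ neighbors in $H$. The number of ways to place the remaining
$M-dh-j$ bonds under this condition is
\begin{equation}\label{eq:outer}
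W=[x^{M-dh-j}]\ \Big[\sum_{i<d}\binom hix^i\Big]^r(1+x)^{r(r-1)/2}.
\end{equation}
The assembled graph has core $C$ and hull $H$ exactly when there is no
\emph{stuck} set, that is, no non-empty set $U$ of outer nodes which all have
more than $d$ neighbors in $U\cup H$. We postpone this condition. With
$x=c/N$, $\eta=h/N$ and $\e=j/N$ as free variables, $\binom NhQW$ has
exponential order $N^Me^{N\tilde s}$, where
$\tilde s(\eta,\e,\alpha)=\min_c[\Psi-\alpha\ln c]$ and
\begin{equation}
\Psi=\eta\ln\frac{f(\lambda)e^{-\lambda/2}}{\eta}
+(1-\eta)\ln\frac{g(\theta)}{1-\eta}
+(d\eta+\e)\ln\frac\theta\lambda+\frac c2(1-\eta)^2 .
\end{equation}
Here $\theta=c\eta$ and $u(\lambda)=\e/\eta$, a condition which makes $\Psi$
stationary in $\lambda$. Differentiation gives
\begin{equation}
\Psi_\e=\ln\frac\theta\lambda,\qquad\Psi_{\e\e}=-\frac2{\sigma\eta},\qquad
\Psi_\eta=\ln R+\kappa(1-R),\qquad
R=\frac{(1-\eta)\,\theta^d}{\kappa\eta\,(d-1)!\,g(\theta)} .
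\end{equation}
At the point \eqref{eq:param} we have $R=1$, $c\Psi_c=\alpha$ and
$\tilde s=s$. Along the curve $\lambda=qc\eta$, with $c$ and $q$ fixed,
$\Psi_\e$ is constant, and at that point
\begin{equation}\label{eq:schur}
\frac{d\Psi_\eta}{d\eta}=(1-\kappa)\frac{d\ln R}{d\eta}
=-\frac{(1-\kappa)\Gamma}{\eta(1-\eta)},\qquad
\Gamma=1-\kappa+(1-\eta)(\theta-\lambda)>0 .
\end{equation}
The Hessian of $\Psi$ in $(\eta,\e)$ is thus negative definite, and its
determinant is the product of $\Psi_{\e\e}$ and \eqref{eq:schur}. The Hessian
form of $\tilde s$ is obtained from it by subtracting
$(d\alpha-c\Psi_{c\eta}d\eta-c\Psi_{c\e}d\e)^2/\Lambda$, where
$\Lambda=(c\partial_c)^2\Psi>0$. It is negative definite too. So
$s(\alpha,\e)$ is a non-degenerate local maximum over $\eta$. Its own Hessian
is negative definite, and its gradient is $(-\ln c,-\ln q)$.
Eqs.~\eqref{eq:param} give $\partial\ln c/\partial\ln\lambda=\Gamma$, so the
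Hessian of $s$ has determinant $\Gamma/\Delta$. Comparing determinants,
\begin{equation}\label{eq:det}
\Delta>0,\qquad\frac{\partial\alpha}{\partial\lambda}>0,\qquad
\Lambda\,|\tilde s_{\eta\eta}|=\frac{2(1-\kappa)\Delta}{\sigma\eta^2(1-\eta)} .
\end{equation}

It follows that $\e$ increases with $q$ at fixed $\alpha$, and that
$\alpha(\lambda_c,q)$ decreases with $q$. Moreover $2\alpha\geq\lambda$. When
$q\to0$ with $\lambda$ bounded, $\eta\to1$ and $\nu-\kappa\to0$, so
$2\alpha=\lambda\eta+\nu(1+\eta)$ gives $\alpha-\e\to d$. These facts prove
the bijection in Result~2.

\emph{(iii) Stuck sets.} Take a uniform placement counted by
\eqref{eq:outer}, with parameters tending to the saddle point. The numbers of
bonds from the outer nodes to $H$ have the limiting empirical law
$\P(Y=i)=\theta^i/[i!\,g(\theta)]$, $i<d$. Given these numbers, the outer
nodes induce a uniform random graph, whose mean degree tends to $\nu$.

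Call an outer node \emph{$t$-supported} if it is the root of a tree of
non-backtracking walks in which every outer node at depth less than $t$ has
$d$ children, hull nodes being leaves. The fraction of such nodes tends to
$w_t$, where $w_0=1$ and
\begin{equation}\label{eq:wt}
w_{t+1}=\P[Y+{\rm Poisson}(\nu w_t)\geq d]
=\int_0^{\nu w_t}\frac{e^{-a}(\theta+a)^{d-1}}{(d-1)!\,g(\theta)}\,da
\leq\kappa w_t .
\end{equation}
The inequality holds because the integrand decreases, as
$\theta\geq\lambda>d-1$, and starts from $\kappa/\nu$, as $R=1$.

The nodes of a stuck set are $t$-supported for all $t$, so whp any stuck set
has $o(N)$ nodes and bonds. Each of its nodes has at least two neighbors in
it, and those with exactly two have $Y=d-1$. The nodes with $Y=d-1$ induce a
random graph of mean degree $\kappa<1$. The bound \eqref{eq:kernel} therefore
applies again, and whp every stuck set is a union of cycles of that graph.
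Conversely any such cycle is stuck. The probability of having no stuck set
thus tends to the probability
$\sqrt{1-\kappa}\,e^{\kappa/2+\kappa^2/4}$ that this graph is a
forest~\cite{ER}.

\emph{(iv) The local count.} Let $\W$ be the set of graphs with $M$ bonds for
which $n/h$, $h/N$ and $j/N$ lie in small fixed intervals around their saddle
values. Each interval is taken small enough, relative to the previous one,
for the above maxima to be interior. The local limit theorem gives
\begin{equation}
W\sim\frac{x^{-(M-dh-j)}\,g(\theta)^re^{xr^2/2}}{\sqrt{2\pi N\Lambda}}\,
\exp\Big\{-\frac\nu2-\frac{\nu^2}4
-\frac{1-\eta}{2\eta}\,\frac{\theta^2g''(\theta)}{g(\theta)}\Big\},
\end{equation}
and for $R=1$ the last term in the braces equals
$[\kappa(\theta+d-1)-\theta\nu]/2$. We multiply by $\binom NhQ$ and by the
probability found in (iii), sum over $h$, and use \eqref{eq:det}. For $j/N$
tending to its saddle value, the number of graphs of $\W$ with excess $j$ is
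asymptotic to
\begin{equation}\label{eq:local}
\frac{e^\chi}{2\pi}\sqrt{\frac{1-\kappa}{\Delta}}\;N^{M-1}e^{Ns(M/N,\,j/N)} .
\end{equation}
Up to a constant factor, this is also an upper bound for all $j$ in the
interval.

Let $\W_0$ be the part of $\W$ where $J\leq k$, that is, $j\leq k-\ell$.
Since $s$ is concave with $s_\e=-\ln q>0$, the sum of \eqref{eq:local} is
asymptotically geometric. Thus $|\W_0|$ is asymptotic to the right-hand side
of \eqref{eq:main}, and in $\W_0$ the variables $h$ and $k-J$ behave as
stated. The core is uniform given $(n,m)$, so by Result~1 almost all graphs
of $\W_0$ have $E_r=J_+\leq k$. No graph of $\W\setminus\W_0$ has
$E_r\leq k$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\paragraph*{Absence of competing states ---}

It remains to exclude graphs outside $\W$, such as those with a small or
empty core. We do not need to count them, because the matroid structure
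forbids metastability.

Call $G$ \emph{stable} if every graph $G'$ obtained from it by moving at most
$N^{2/3}$ bonds lies in $\W$. We claim that almost all $G\in\W_0$ are stable.
By the independent descriptions of the three parts, $\sum_v(\deg v)^2/N$ is
bounded in probability. Hence any $o(N)$ nodes carry $o(N)$ bonds, and have
$o(N)$ nodes within any fixed distance $t$. By \eqref{eq:mantle}, the
expected number of directed paths of length $t$ in the mantle is
$O(\kappa^tN)$. We compare the core $C'$ and hull $H'$ of $G'$ with $C$ and
$H$, letting $N$ and then $t$ tend to infinity.
\begin{itemize}
\item Peel the graph that $G'$ induces on $C$, one node at a time. The excess
stays above $j_+-o(N)$, so by (e) the process stops after $o(N)$ steps. Thus
$|C\setminus C'|=o(N)$.
\item A mantle node lies in $H'$ unless a directed mantle path of length $t$
starts from it, or it is within distance $t$ of a moved bond or of
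$C\setminus C'$. Thus $|H\setminus H'|=o(N)$.
\item Each node of $H'$ is the root of an infinite $d$-ary tree of
non-backtracking walks in $G'$. An outer node of $G$ which lies in $H'$ is
then $t$-supported, or within distance $t$ of a moved bond. By
\eqref{eq:wt}, $|H'\setminus H|=o(N)$.
\item A mantle node of $G$ which lies in $C'$ has more than $d$ neighbors
there. So it touches a moved bond, or is adjacent to $H'\setminus H$, or is
pointed to by another such node. Iterating $t$ times gives
$|C'\setminus C|=o(N)$.
\end{itemize}
So $n$, $h$ and $j$ change by $o(N)$, which proves the claim.

The graphs counted by $\N(M,k)$ are the bases of a matroid of rank $M$,
obtained from the original one by elongation and truncation. Its rank
function is $\min(|G|,\,|G|-E_r[G]+k,\,M)$, where $|G|$ is the number of
bonds. Anari, Liu, Oveis Gharan and Vinzant~\cite{ALOV} proved that, for any
matroid of rank $M$, the following walk has spectral gap at least $1/M$:
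delete a uniform element of the current basis, and complete the rest to a
uniform basis. This walk is reversible for the uniform measure $\pi$ on
bases.

Let $\mathcal{S}$ be the set of stable bases, and let
$\varphi(G)=[1-N^{-2/3}{\rm dist}(G,\mathcal{S})]_+$, where the distance is
the number of bonds to be moved. This function equals 1 on $\mathcal{S}$,
vanishes outside $\W$, and changes by at most $N^{-2/3}$ in one step. The gap
inequality gives
\begin{equation}\label{eq:gap}
\pi(\mathcal{S})\,[1-\pi(\W)]\leq{\rm Var}_\pi\varphi\leq MN^{-4/3}\,\pi(\W).
\end{equation}
We have shown that $\pi(\mathcal{S})\sim\pi(\W)$. Hence $\pi(\W)\to1$, and
Result~2 is proved.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\paragraph*{Intermediate phase ---}

Define $\alpha_c(y)=\alpha(\lambda_c,e^{-y})$, which increases from
$\alpha_c$ at $y=0$ to $d$ at $y=\infty$. For $\alpha<\alpha_c$, almost all
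graphs have $E_r=0$~\cite{orient,Peled}, and $\P_y$ is asymptotically
uniform. The two other phases are as follows.

\medskip\noindent
{\bf Result 3.} {\it Let $0<y\leq\infty$ and $\alpha_c<\alpha<\alpha_c(y)$,
and let $q\in(e^{-y},1)$ solve $\alpha(\lambda_c,q)=\alpha$. In both models,
whp $E_r=J_+$, and for every integer $i$}
\begin{equation}\label{eq:law}
\P_y(J=i)\to\frac{(1-q)(q-e^{-y})}{q(1-e^{-y})}\;q^{-i}e^{-yi_+},\qquad
\Z_N(y)\sim\frac{q(1-e^{-y})}{q-e^{-y}}\;\N(M,0).
\end{equation}
{\it Whp, if $J<0$ no subgraph with more than three nodes is rigid, while if
$J\geq0$ the largest rigid subgraph is the hull, with $\eta N+o(N)$ nodes.
Rigidity and stress percolate with limiting probabilities}
\begin{equation}\label{eq:prob}
P_{\rm rigid}=\frac{1-q}{1-e^{-y}},\qquad
P_{\rm stress}=\frac{e^{-y}}{q}\,P_{\rm rigid}.
\end{equation}
{\it If instead $0<y<\infty$ and $\alpha>\alpha_c(y)$, take $q=e^{-y}$ and
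$\lambda$ with $\alpha(\lambda,q)=M/N$, and put
$\alpha'=\partial\alpha/\partial\ln\lambda$. Then $E_r$ is asymptotically
Gaussian with mean $N\e$ and variance $N\Delta/\alpha'$, and}
\begin{equation}\label{eq:unsat}
\Z_N(y)\sim q^\ell e^\chi\sqrt{\frac{1-\kappa}{2\pi N\alpha'}}\;
N^Me^{N(s-y\e)} .
\end{equation}

By \eqref{eq:mix}, $\P_y$ is a mixture of the uniform measures of Result~2,
with weights proportional to $e^{-yk}\N(M,k)$. The exponent $s-y\e$ is
strictly concave in $\e$, with slope $-\ln q-y$. The values of $k$ not
covered by Result~2 contribute an exponentially small fraction. Near and
above $N\bar\e$, we bound $\N$ by the number of all graphs, whose exponent is
$s(\alpha,\bar\e)=\alpha-\alpha\ln2\alpha$. Near $M-dN$, which matters only
if $\alpha\geq d$, we use that $\N$ increases with $k$ and vanishes for
$k<M-dN$.

For $\alpha>\alpha_c(y)$ the exponent has an interior maximum at $q=e^{-y}$,
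with second derivative $-\alpha'/\Delta$. A Gaussian sum gives
\eqref{eq:unsat} and the law of $k$, and $k-E_r$ is bounded in probability.
For $\alpha<\alpha_c(y)$ the maximum is at $\e=0$, with negative slope, so
$k$ is asymptotically geometric with ratio $e^{-y}/q$. By Result~2, $k-J$ is
asymptotically an independent geometric variable with ratio $q$. Their
difference has the law \eqref{eq:law}.

We now identify the rigid subgraphs. A first moment bound over the three
parts of the graph shows that whp no four nodes span five bonds. A rigid set
$S$ with more than three nodes is then not complete, so $|S|\geq d+2$ and
$j(S)\geq-\ell$. Peel from $S$ its nodes outside $C$. We never meet a set of
$d+2$ nodes, since with excess at least $-\ell$ it would lack at most one
bond. So $|S\cap C|>d+2$ and $j(S\cap C)\geq-\ell$. By (a), (c) and (e) this
is impossible when $J<0$.

When $J\geq0$ the core is rigid, and so is $H$. If $S$ had nodes outside $H$,
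peeling would remove them with at most $d$ bonds each, and the last one with
fewer. The rank of $S$ would be less than $d|S|-\ell$. Hence $S\subset H$.
Finally, by Result~1, there is no stress when $J\leq0$, and almost all core
bonds are stressed when $J\geq1$. Summing \eqref{eq:law} over $i\geq0$ and
over $i\geq1$ gives \eqref{eq:prob}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\paragraph*{Zero temperature ---}

At $y=\infty$ the network is a uniform stress-free graph. The AIP extends up
to $\alpha=d$, and $P_{\rm rigid}=1-q$. For $d=2$, where
$\lambda_c\simeq2.688$ and $\alpha_c\simeq1.794$, this probability equals
$1/2$ at $\alpha\simeq1.903$, whereas the middle of the phase is at $1.897$.
It is therefore not exactly linear in $\alpha$, although a nearly linear law
is seen on the triangular lattice~\cite{CBM}.

At the end point $M=dN-\ell$, the stress-free graphs are the minimally rigid
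ones.

\medskip\noindent
{\bf Result 4.} {\it In both models, with $\xi$ given by \eqref{eq:xi} at
$\lambda_c$, the number of minimally rigid graphs on $N$ nodes is}
\begin{equation}\label{eq:laman}
\N(dN-\ell,0)\sim\frac{e^{-\xi}}{\sqrt{\pi\lambda_cN}}
\Big(\frac N{\lambda_c}\Big)^{dN-\ell}
\big(f(\lambda_c)\,e^{-\lambda_c/2}\big)^N .
\end{equation}

Indeed, in a stress-free graph a non-empty core has excess at most $-\ell$.
As peeling starts from excess $-\ell$, it removes exactly $d$ bonds with each
node, so $h=N$ and $J=0$. Let $\W$ now be defined by the interval for $n/N$
alone. By Result~1 it contains $(1+o(1))Q(N,-\ell)$ minimally rigid graphs.
The stability argument and \eqref{eq:gap} apply as before, with no outer
nodes. Eq.~\eqref{eq:laman} follows from \eqref{eq:hull}, whose exponent is
stationary in $\lambda$, and from $\sigma=\lambda_c(1-\kappa)$ at
$\lambda_c$. The exponential rate is the one found by Gruda and
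Peled~\cite{GP}. In the plane, the number of Laman graphs is asymptotic to
$a\,b^NN^{2N-7/2}$, with $a\simeq0.055$ and $b\simeq0.3976$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\paragraph*{Discussion ---}

In the AIP, the network holds the Maxwell count of an extensive core within a
few units of zero. Entropy favors each further unit by a factor $1/q$, and
energy penalizes it by $e^{-y}$ once the count is positive. The sign of this
one integer separates graphs whose rigid clusters have at most three nodes
from graphs with a giant one. This explains, on random graphs, why rigidity
and stress percolate with probabilities between 0 and 1, the second smaller
than the first, as was observed in a related model~\cite{BBLS}.

We have not treated negative temperatures, the transition lines themselves,
or lattices. Two steps of the argument may be useful elsewhere. The
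incompatibility of stress with localized flexes reduces generic rigidity to
counting, without a combinatorial characterization of rigid graphs.
Inequality~\eqref{eq:gap} holds for any matroid, and shows that a saddle
point which is stable under rewiring carries almost all the weight.

\end{document}
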